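\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\title{The large genus limit of the Masur--Veech measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

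\begin{document}

\begin{abstract}
We determine the Benjamini--Schramm limit of random translation surfaces along arbitrary sequences of strata of growing genus, including the minimal strata. The limit is a Poisson plane whose cone angles may be infinite. This is deduced from a global description of the Masur--Veech measure. In suitable coordinates on zippered rectangles its density is, up to an elementary factor, the inverse determinant of a Markov chain. We show that in large genus it is contiguous to the law of a uniform permutation with independent uniform labels, and we find the limit of the density. In particular the weights of the permutations do not become uniform, but converge to a random product of zeta values.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mu=(m_1,\dots,m_s)$ be a partition of $2g-2$ into positive integers. The stratum $\cH(\mu)$ parametrizes translation surfaces with cone angles $2\pi k_1,\dots,2\pi k_s$, where $k_i=m_i+1$. It has complex dimension
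\[
d=2g+s-1=1+k_1+\dots+k_s,
\]
and its surfaces of any fixed area carry the Masur--Veech probability measure \cite{Masur,Veech}. A basic problem is to describe what a random surface looks like when $g$ is large. For the principal stratum, Bowen, Rafi and Vallejos \cite{BRV} found the limit of the geometry seen from a random point. In this paper we solve the same problem for all strata. The limits are the following surfaces.

\begin{definition}
Let $\kappa$ be a probability measure on $\{2,3,\dots,\infty\}$. A \emph{sheet} is a copy of $\RR^2$, or of the upper or lower half-plane, equipped with a Poisson process of intensity one whose points carry independent marks of law $\kappa$. From each point we slit the sheet along the horizontal ray leading away from the vertical axis.

The \emph{Poisson plane} $\Pi_\kappa$ is built from a sheet $\RR^2$, based at the origin. Into the slit of a point with mark $k$ we glue a chain of $2k-2$ independent half-plane sheets with origin at that point, so that the cone angle becomes $2\pi k$. These are numbered by $0<|j|<k$, with $j=1,2,\dots$ counted from the upper bank and $j=-1,-2,\dots$ from the lower bank. For $k=\infty$ there is an infinite chain on each bank. The construction is repeated in every new sheet.
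\end{definition}

A generic pointed translation surface $(X,x)$ also has sheets. The point $(u,v)$ of the first sheet is reached from $x$ by moving vertically by $v$ and then horizontally by $u$, and a slit begins wherever the horizontal leg runs into a zero. The remaining $2k-2$ vertical separatrices of that zero are the axes of the next sheets.

For an integer $R\ge2$, the \emph{$R$-neighborhood} $N_R(X,x)$ is defined as follows. Keep the box $|u|,|v|<R$ in each sheet. At each zero in such a box, record its coordinates and $\min(k,R)$, and pass to the sheets with $|j|<\min(k,R)$. Stop after $R$ generations. The result consists of discrete data and finitely many real numbers, so it is a point of a countable disjoint union of Euclidean spaces. We call it \emph{embedded} if the disjoint union of these open slit boxes injects into $X$.

Finally let
\[
\kappa_\mu=\frac1{d-1}\sum_{i=1}^s k_i\,\delta_{k_i}.
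\]
This is a probability measure on the compact space $\{2,3,\dots,\infty\}$, so every sequence of strata has a subsequence along which it converges.

\begin{theorem}[Main theorem]\label{thm:main}
Consider a sequence of strata with $g\to\infty$ and $\kappa_\mu\to\kappa$. Let $X$ be a Masur--Veech random surface of area $d$ in $\cH(\mu)$, or in a non-hyperelliptic component of it, and let $x\in X$ be a uniform point. Then for every $R$ the conditional law of $N_R(X,x)$ given $X$ converges in probability to the law of the $R$-neighborhood of the base point of $\Pi_\kappa$. Moreover $N_R(X,x)$ is embedded with probability tending to one.
\end{theorem}

For the minimal strata $\cH(2g-2)$ one has $\kappa=\delta_\infty$. Although the surface has a single zero, the limit has infinitely many singular points, all of infinite angle.

\subsection*{A model for the Masur--Veech measure}
We obtain Theorem~\ref{thm:main} from a statement about the whole surface. Choose a rightward horizontal separatrix of $X$ uniformly at random. Veech's construction presents $X$, in infinitely many ways, as a union of rectangles $R_1,\dots,R_d$ standing on an initial segment of the separatrix. Fix $T>0$, and take the longest segment for which the heights of the rectangles add up to at least $T$. After reflecting $X$ in the horizontal direction if necessary, the right side of $R_i$ contains a zero exactly when $i<d$.

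Let $p_i\in(0,1)$ be the fraction of that side lying below the zero, and let $\pi\in S_d$ be the permutation of the first return map of the vertical flow. We write $\bP_\mu$ for the law of $(\pi,p)$. It lives on $\cR(\mu)\times(0,1)^{d-1}$, where $\cR(\mu)$ is the set of irreducible permutations belonging to $\cH(\mu)$. We write $\bQ_\mu$ for the uniform probability measure on this space.

Let $P(i,j)$ be the fraction of the right side of $R_i$ which is glued to $R_j$. This is a stochastic matrix depending only on $(\pi,p)$; it is written out in \eqref{eq:P}. Let $u$ be its stationary probability vector, and put
\begin{equation}\label{eq:D}
\Delta=\prod_{\xi}(1-\xi),\qquad \theta=u(d),\qquad
D=\frac{-\log(1-\theta)}{\theta}\cdot\frac1\Delta .
\end{equation}
Here $\xi$ runs over the eigenvalues of $P$, with one copy of the eigenvalue $1$ omitted.

\begin{theorem}[Determinant formula]\label{thm:formula}
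For every stratum and every $T$, the density of $\bP_\mu$ with respect to $\bQ_\mu$ is proportional to $D$. The Masur--Veech volume is
\[
\Vol\cH(\mu)=\frac{4\,|\Aut\mu|}{(d-1)\,(d-1)!}\sum_{\pi\in\cR(\mu)}\int_{(0,1)^{d-1}}D(\pi,p)\,dp .
\]
\end{theorem}

Here $\Aut\mu$ is the group of permutations of the zeros preserving their orders. To describe the limit of the density, let $C_2,C_3,\dots$ be independent Poisson variables with means
\[
c_k=\frac{2^k-2}{k},
\]
and let $C_1=0$. Let $q_{k,i}$ be independent variables, independent also of the $C_k$, such that $q_{k,i}$ is a product of $k$ independent uniform variables on $(0,1)$. Set
\begin{equation}\label{eq:W}
W_R=\prod_{k=1}^R\Big(e^{-1/k}\prod_{i=1}^{C_k}\frac1{1-q_{k,i}}\Big),\qquad W=\lim_{R\to\infty}W_R .
\end{equation}

\begin{theorem}[Contiguity]\label{thm:contig}
Along any sequence of strata with $g\to\infty$, the densities $d\bP_\mu/d\bQ_\mu$ are uniformly integrable and converge in law, under $\bQ_\mu$, to the positive variable $2W$. Consequently a sequence of events has $\bP_\mu$-probability tending to zero if and only if it has $\bQ_\mu$-probability tending to zero.
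\end{theorem}

The limit $W$ does not depend on the orders of the zeros.

\subsection*{Applications to interval exchanges}
Theorem~\ref{thm:contig} describes the invariant measure of the Rauzy--Veech renormalization flow when the number of intervals is large.

\begin{corollary}\label{cor:iet}
Let $g\to\infty$.
\begin{enumerate}
\item If $\pi$ is uniform in $\cR(\mu)$, then its normalized weight $|\cR(\mu)|\,\bP_\mu(\pi)$ converges in law to
\[
\prod_{k\ge2}\zeta(k)^{C_k}\,e^{-c_k(\zeta(k)-1)} .
\]
\item Let $X$ have area $d$ and let $T=2d$. The empirical distribution of the widths and heights $(\lambda_i,h_i)$ of the rectangles converges in probability to the law with density $h^2e^{-h(1+\lambda)}$. In particular the lengths of the exchanged intervals have limiting density $2(1+\lambda)^{-3}$.
\end{enumerate}
\end{corollary}

\subsection{Relationship to previous work}
The closest earlier result is that of Bowen, Rafi and Vallejos \cite{BRV}, who introduced the Poisson translation plane and proved convergence to it for the principal stratum. That is the case $\kappa=\delta_2$ of Theorem~\ref{thm:main}, in a different parametrization. Masur, Rafi and Randecker studied the covering radius \cite{MRR1} and the lengths of short saddle connections \cite{MRR2} in large genus. We know of no earlier determination of the local limit for the other strata, and of no earlier analogue of Theorem~\ref{thm:contig} for any stratum.

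The one deep input is the volume asymptotic conjectured by Eskin and Zorich and proved by Aggarwal \cite{Agg}; see also \cite{CMSZ}. Our argument gives no rate of convergence.

Several techniques are borrowed from probability and combinatorics. The change of variables between transition probabilities and flows, with a determinant as Jacobian, comes from Sabot's work on random walks in Dirichlet environment \cite{Sabot}. Describing a limiting density through short cycles is the method of Robinson and Wormald \cite{RW} and Janson \cite{Janson}. Stationary vectors of sparse random digraphs were approximated locally in \cite{BCS}, and the Gamma law which appears here is the one from the $q$-model of \cite{CLMNW}. Boccara's counting formula \cite{Boccara} was applied to Rauzy classes by Delecroix \cite{Delecroix}.

\subsection{Outline of the proof}
The heights of the rectangles form a stationary vector of $P$, so $(\pi,p)$ determines all vertical periods up to scale. Computing the Jacobian gives Theorem~\ref{thm:formula}. This is done in Section~\ref{sec:formula}.

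The next three sections take place under the uniform measure. In Section~\ref{sec:explore} we show that the graph of $P$ can be explored like a configuration model. In Section~\ref{sec:stationary} we run two random walks on it, and deduce that $P$ mixes rapidly and that $u$ is determined locally. In Section~\ref{sec:contig} this gives a lower bound for $D$ by a product over short cycles, whose limit $W$ has mean $1/2$. The volume asymptotic says that the mean of $D$ also tends to $1/2$. So no mass is left for exceptional configurations, and Theorem~\ref{thm:contig} follows.

In Section~\ref{sec:local} we take $T$ large. The base segment is then so sparse that a typical neighborhood misses it, and the neighborhood can be read off from the graph of $P$. This proves Theorem~\ref{thm:main}. Section~\ref{sec:example} works out the formula for the torus.

\section{Basic setup and notation}

\subsection{Volumes}
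Let $\widetilde\cH(\mu)$ be the space of surfaces in $\cH(\mu)$, with unlabeled zeros, together with a rightward horizontal separatrix. Each surface has $d-1$ such separatrices. Let $\nu$ be Lebesgue measure in period coordinates, with the integer lattice of covolume one.

By the usual convention, $\Vol\cH(\mu)$ is $2d$ times the measure of the set of surfaces with labeled zeros and area at most one. By homogeneity,
\begin{equation}\label{eq:M}
M(\mu):=\int_{\widetilde\cH(\mu)}e^{-\area}\,d\nu=\frac{(d-1)\,(d-1)!}{2\,|\Aut\mu|}\Vol\cH(\mu).
\end{equation}
We work with the probability measure $e^{-\area}\nu/M(\mu)$. Under it the area has the Gamma law of parameter $d$, and the rescaled surface is Masur--Veech distributed and independent of the area. Since $\area/d\to1$ in probability, it suffices to prove our limit theorems for this measure.

\begin{theorem}[\cite{Agg}]\label{thm:agg}
Uniformly in $\mu$, one has $\Vol\cH(\mu)=(4+o(1))/(k_1\cdots k_s)$ as $g\to\infty$.
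\end{theorem}

With $z_\mu=|\Aut\mu|\,k_1\cdots k_s$, this reads
\begin{equation}\label{eq:Masym}
M(\mu)=(2+o(1))\,d!/z_\mu .
\end{equation}
Hyperelliptic components carry a vanishing share of the volume \cite{AEZ}, and the odd and even components have asymptotically equal volumes \cite{CMSZ}. Thus every non-hyperelliptic component has probability at least $1/2-o(1)$. It is therefore enough to prove Theorem~\ref{thm:main} for the whole stratum.

\subsection{Zippered rectangles}
For $\pi\in S_d$ put $n=d+1$ and $V=\{0,\dots,d\}$, and consider the $n$-cycles
\[
\sigma=(0,1,\dots,d),\qquad \sigma'=(0,\pi^{-1}(1),\dots,\pi^{-1}(d)).
\]
Put $\rho=\sigma^{-1}\sigma'$ and $m=\pi^{-1}(d)=\rho^{-1}(d)$.

Let $\cC(\mu)$ be the set of permutations of $V$ which have no cycle contained in $\{0,d\}$, and which have cycle type $(k_1,\dots,k_s)$ once $0$ and $d$ are erased from their cycles. Such permutations have no fixed points. They are even, because $n-s=2g$. Let $\cS(\mu)$ be the set of $\pi$ with $\rho\in\cC(\mu)$. Recall that $\pi$ is irreducible if it preserves no set $\{1,\dots,j\}$ with $0<j<d$.

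A \emph{datum} is a triple $(\pi,\lambda,\tau)$ with $\pi$ irreducible, $\lambda\in\RR_{>0}^d$ and $\tau\in\RR^d$, such that
\[
a_i=\sum_{j\le i}\tau_j,\qquad b_i=-\sum_{\pi(j)\le i}\tau_j
\]
are positive for $0<i<d$. It defines a surface with a marked separatrix, made of rectangles $R_i$ of width $\lambda_i$ and height
\begin{equation}\label{eq:h}
h_i=a_{i-1}+b_{\pi(i)-1}=a_i+b_{\pi(i)} .
\end{equation}
Write $|h|=\sum h_i$. We use the following facts from \cite{Veech}; see \cite{Viana} for an exposition.

\begin{enumerate}
\item[(Z1)] The surface lies in $\cH(\mu)$ exactly when $\pi\in\cS(\mu)$. Thus $\cR(\mu)$ is the set of irreducible elements of $\cS(\mu)$. In these coordinates $\nu=d\lambda\,d\tau$.
\item[(Z2)] The data of almost every point of $\widetilde\cH(\mu)$ form one bi-infinite orbit of Rauzy--Veech induction. Along it the base segment shrinks and $|h|$ increases from $0$ to $\infty$. The predecessor of a datum with $a_d<0$ has total height $|h|-h_d$.
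\item[(Z3)] Suppose $a_d<0$. For $i<d$ the right side of $R_i$ has a zero at height $a_i$. The part below the zero is glued to the left side of $R_{\sigma i}$. The part above it is glued to the left side of $R_{\sigma'i}$ if $i\ne m$, and of $R_{\sigma'd}$ if $i=m$. The whole right side of $R_d$ is glued to $R_{\sigma'd}$.
\end{enumerate}

Reflection in the horizontal direction preserves $\nu$ and $|h|$, replaces $\pi$ by $\pi^{-1}$, and changes the sign of $a_d$. Hence the data with
\begin{equation}\label{eq:domain}
a_d<0,\qquad |h|-h_d<T\le|h|
\end{equation}
parametrize a subset of $\widetilde\cH(\mu)$ of mass $M(\mu)/2$, whose mirror image is its complement up to a null set.

\subsection{The Markov chain}
For every $\pi\in\cS(\mu)$, irreducible or not, define a directed graph $G$ on $\{1,\dots,d\}$ and a stochastic matrix $P$ by the following edges and probabilities:
\begin{equation}\label{eq:P}
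i\xrightarrow{\;p_i\;}\sigma i\quad(i\neq d),\qquad
i\xrightarrow{\;1-p_i\;}\sigma'i\quad(i\ne d,m),\qquad
m\xrightarrow{\;1-p_m\;}\sigma'd,\qquad
d\xrightarrow{\;1\;}\sigma'd .
\end{equation}
By (Z3), with $p_i=a_i/h_i$, this is the matrix from the introduction. Edges correspond to vertical segments along which two rectangles are glued. The \emph{length} of an edge is the length of that segment. We call the first two kinds of edges \emph{lower} and \emph{upper}.

\begin{convention}
All limits are taken as $g\to\infty$, and all estimates are uniform in $\mu$. In Sections~\ref{sec:explore}--\ref{sec:contig}, probabilities and expectations refer to the uniform measure on $\cS(\mu)\times(0,1)^{d-1}$. By Corollary~\ref{cor:irred} below, it differs from $\bQ_\mu$ by $o(1)$ in total variation.
\end{convention}

\section{The determinant formula}\label{sec:formula}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
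Fix $\pi\in\cR(\mu)$. The edge lengths are $a_i$ and $b_{\pi(i)}$ for $i<d$, together with $h_d$. Equation \eqref{eq:h} says that they form a circulation on $G$, that is, the total length entering each vertex equals the total length leaving it. Conversely a positive circulation determines $a_1,\dots,a_{d-1}$ and $a_d=-b_d<0$, hence $\tau$. This correspondence matches integer vectors $\tau$ with integer circulations.

The cone in question is not empty, as one sees by perturbing $\tau_i=\pi(i)-i$. So $G$ is strongly connected. For each $p$ the equation $hP=h$ therefore has a positive solution, unique up to scale, and $(p,|h|)$ are global coordinates on the cone.

On the space $\RR^{2d-1}$ of all edge lengths use the integral coordinates $a_1,\dots,a_{d-1},h_1,\dots,h_d$, where $h_i$ is the total length leaving $i$. For $i<d$ let $F_i$ be $h_i$ minus the total length entering $i$. Since $G$ is connected, $F\colon\ZZ^{2d-1}\to\ZZ^{d-1}$ is surjective. Thus $d\tau=\delta(F)\,da\,dh$.

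Substitute $a_i=p_ih_i$. Then $da=h_1\cdots h_{d-1}\,dp$ and $F_i=(h-hP)_i$. Integrating out $h_1,\dots,h_{d-1}$ gives
\[
d\tau=\frac{h_1\cdots h_{d-1}}{\Delta_d}\,dp\,dh_d ,
\]
where $\Delta_i$ is the principal minor of $I-P$ omitting the index $i$. All rows of the adjugate of $I-P$ are equal to one stationary vector, so $u(i)$ is proportional to $\Delta_i$. Also $\sum_i\Delta_i=\Delta$. Hence $\Delta_d=\theta\Delta$, and since $h_d=\theta|h|$,
\[
d\tau=\frac{h_1\cdots h_{d-1}}{\Delta}\,dp\,d|h| .
\]

The area is $\sum\lambda_ih_i$, so integrating $e^{-\area}$ over $\lambda$ contributes $(h_1\cdots h_d)^{-1}$. By \eqref{eq:domain}, the density of $(\pi,p)$ is
\[
\frac1\Delta\int_T^{T/(1-\theta)}\frac{d|h|}{\theta|h|}=D .
\]
Its total mass is $M(\mu)/2$, and \eqref{eq:M} gives the volume formula.

The map $\operatorname{diag}(e^t,e^{-t})$ preserves the Masur--Veech measure on surfaces of a fixed area and rescales $T$. So the law of $(\pi,p)$ on such surfaces depends neither on $T$ nor, by scaling, on the area. It is therefore the law just computed.
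\end{proof}

Condition \eqref{eq:domain} does not involve $\lambda$. The same computation thus gives the following.

\begin{lemma}\label{lem:areas}
The areas $\lambda_ih_i$ are independent exponential variables of mean one, independent of $(\pi,p,|h|)$.
\end{lemma}

\section{Exploring a random permutation}\label{sec:explore}

It is convenient to fix $\rho$ and let $\sigma$ vary. Consider the pairs $(\sigma,\rho)$ of permutations of $V$ such that
\begin{equation}\label{eq:pairs}
\rho\in\cC(\mu),\qquad \sigma(d)=0,\qquad \sigma\text{ and }\sigma'=\sigma\rho\text{ are $n$-cycles}.
\end{equation}
Each pair has exactly one relabeling of $1,\dots,d-1$ which turns $\sigma$ into $(0,1,\dots,d)$. So a uniform pair gives a uniform element of $\cS(\mu)$, and \eqref{eq:P} defines the same graph up to relabeling. We condition on $\rho$; all estimates will be uniform in it.

Call an injective partial map $\alpha$ from $V$ to $V$ \emph{admissible} if $\alpha(d)=0$ and neither $\alpha$ nor $\rho\alpha$ has a cycle.

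\begin{lemma}\label{lem:complete}
An admissible map defined at $k\le\sqrt n$ points has
\[
\Big(1+O\big(\tfrac kn\big)\Big)\frac{2\,(n-k-1)!}{n}
\]
extensions $\sigma$ satisfying \eqref{eq:pairs}.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be the domain and range of $\alpha$. Define bijections $\beta,\beta'\colon V\setminus B\to V\setminus A$ as follows. To get $\beta(y)$, start at $y$ and apply $\alpha$ until the point is outside $A$. To get $\beta'(y)$, start at $\rho y$ and apply $\rho\alpha$ in the same way.

For any permutation $\sigma$ extending $\alpha$, the first return maps of $\sigma$ and $\rho\sigma$ to $V\setminus A$ are $\gamma=\beta\sigma$ and $\vartheta\gamma$, where $\vartheta=\beta'\beta^{-1}$. By admissibility no cycle is lost in passing to these return maps. Hence $\vartheta$ has the same sign as $\rho$, and we have to count the $N$-cycles $\gamma$ for which $\vartheta\gamma$ is an $N$-cycle, where $N=n-k$.

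If $\vartheta$ has cycle lengths $\ell_1,\ell_2,\dots$, then by Boccara's formula \cite{Boccara} this number is
\[
(N-1)!\int_0^1\prod_j\big((1-x)^{\ell_j}-(-x)^{\ell_j}\big)\,dx .
\]
As $\vartheta$ is even, the integrand is symmetric about $1/2$. As $\vartheta$ agrees with $\rho$ at all but $3k$ points, it has $f\le3k$ fixed points. For $x\le1/2$ put $y=x/(1-x)$. The integrand equals
\[
(1-x)^{N-f}\prod_{\ell_j\ge2}\big(1-(-y)^{\ell_j}\big).
\]
It differs from $(1-x)^{N-f}$ by at most
\[
Ny^2\big((1-x)^2(1+y^2)\big)^{(N-f)/2}\le4Nx^2e^{-(N-f)x/2}.
\]
The integral is therefore $2/(N-f+1)+O(N^{-2})$.
\end{proof}

We have $|\cC(\mu)|=(d-1)\,d\cdot(d-1)!/z_\mu$. The map $d\mapsto0$ is admissible unless $\rho(0)=d$, which happens for a proportion $1/d$ of $\cC(\mu)$. The case $k=1$ of the lemma now gives
\begin{equation}\label{eq:count}
|\cS(\mu)|=(2+o(1))\,d!/z_\mu .
\end{equation}
Set $D=0$ for reducible $\pi$. Since the total mass of $D$ is $M(\mu)/2$, equations \eqref{eq:Masym} and \eqref{eq:count} show that
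\begin{equation}\label{eq:mean}
\EE D\to\tfrac12 .
\end{equation}

Dividing the counts for $k+1$ and $k$ gives the rule for exploring $G$.

\begin{corollary}\label{cor:query}
Suppose that $k<\sqrt n-1$ values of $\sigma$ are known and that one further value of $\sigma$ or $\sigma^{-1}$ is revealed. Then $O(k)$ answers are impossible, and each of the others has conditional probability $(1+O(k/n))/n$.
\end{corollary}

The edges leaving the vertices of a cycle of $\rho$ of length $k$ form, away from $0$, $m$ and $d$, a closed path of $2k$ edges. These edges are alternately lower and upper, and they alternate in direction. We call this path a \emph{ring}. Geometrically it consists of the vertical segments around one zero. Each vertex lies on two rings, one through its incoming edges and one through its outgoing edges.

Let $G_\kappa$ be the rooted graph in which every vertex lies on two rings in this way, the rings are joined in a tree, and their sizes $k$ are independent with law $\kappa$. A ring with $k=\infty$ is a bi-infinite path.

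Corollary~\ref{cor:query} shows that each newly revealed point is asymptotically uniform, and in particular is far along $\rho$ from all earlier ones. So if $\kappa_\mu\to\kappa$, the neighborhoods of any fixed radius of two independent uniform vertices of $G$ converge in law to those of the roots of two independent copies of $G_\kappa$.

\section{The stationary vector}\label{sec:stationary}

Put $K=\lceil(\log n)^4\rceil$. Let $u^{(j)}$ be the law of the Markov chain after $j$ steps from a uniform vertex. We write $\|\cdot\|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix.

\subsection{Two random walks}

\begin{lemma}\label{lem:walks}
Uniformly for $0\le j\le i\le K$,
\[
d\,\EE\langle u^{(i)},u^{(j)}\rangle=\tfrac32-\tfrac12\big(\tfrac23\big)^j+o(1),
\qquad\text{and}\qquad \EE\|P^K\|^2=\tfrac32+o(1).
\]
\end{lemma}

\begin{proof}
Each quantity is $d$ times the probability that two walks, independent given $P$, end at the same vertex. In the first case they start at independent uniform vertices, at times $K-i$ and $K-j$. In the second case they start together at a uniform vertex at time $0$. In both cases they stop at time $K$.

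We run the walks in parallel and reveal $\sigma$ only as needed. A step from $v$ selects a \emph{slot} $w$ and moves to $\sigma(w)$. The slot is $v$ or $\rho v$, except that $m$ uses $\rho^2m$ in place of $\rho m$. So two vertices with a common out-neighbor are within distance $2$ along $\rho$.

A \emph{collision} occurs when a starting vertex or a newly revealed value of $\sigma$ is within distance $4$ along $\rho$ of $d$ or of a vertex visited earlier. A common starting vertex is counted once. By Corollary~\ref{cor:query}, the probability of two or more collisions is $O(K^4/n^2)$, and we discard this event. There is then at most one pair of distinct visited vertices within distance $2$, and such a pair contains neither $m$ nor $d$.

When both walks are at a newly visited vertex other than $d$, they make the same choice with probability $\int_0^1(p^2+(1-p)^2)\,dp=2/3$.

\emph{Walks which merge.} Suppose the walks end together, and that $t$ is the last time at which they occupy different vertices $v,v'$. Name these so that $v$ was discovered first. The only collision is then the discovery of $v'$. The explored graph is a forest directed away from the starting vertices, with possible extra edges from $v$ or $v'$ to children of $v$ or $v'$. No extra edge ends at $v$ or at an ancestor of $v$. So $v$ is occupied only at the time of its discovery, and both $v$ and $v'$ are discovered at time $t$.

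For the walks to merge we need $v'=\rho^{\pm1}v$, and both must select the corresponding common slot. Summing over the two signs, this has conditional probability
\[
\big(1+O(K^2/n)\big)\cdot2\cdot\frac1n\cdot\frac14 .
\]
This count is also correct when $\rho v=\rho^{-1}v$, since there are then two common slots. Afterwards the walks must agree for the remaining $K-t-1$ steps.

For independent starts the contribution to $d$ times the probability is therefore
\[
\frac12\sum_{l=0}^{j-1}\Big(\frac23\Big)^l+o(1).
\]
For a common start the walks must also have separated before time $t$. This inserts the factor $1-(2/3)^t$, and the contribution is $3/2+o(1)$.

\emph{Walks which are never apart.} For independent starts, the second walk must start at the current position of the first and then follow it. This contributes $(2/3)^j+o(1)$, which completes the first formula.

For a common start we have to show that the walks agree for all $K$ steps with probability $o(1/n)$. If they visit at least $K^{1/3}$ distinct vertices, the probability is $O((2/3)^{K^{1/3}})=o(1/n)$.

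Otherwise there is a collision. The probability that the first collision occurs at the $l$-th revealed vertex, and that the walks agree until then, is $O(l(2/3)^l/n)$. The sum over $l$ is $O(1/n)$. In addition the walks must agree at least $L=\lfloor K^{2/3}/2\rfloor$ times at one of the first $K^{1/3}$ vertices visited, and this vertex can be taken different from $d$. At the first collision each label has been used at most once by each walk, so its conditional density is bounded. The conditional probability of this further requirement is thus
\[
O\Big(K^{1/3}\int_0^1\big(1-2p(1-p)\big)^{L-1}dp\Big)=O(K^{-1/3})=o(1).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:mix}
With probability tending to one, $1$ is a simple eigenvalue of $P$ and all other eigenvalues lie in the open unit disk. Moreover the quantities
\[
d\,\|u-u^{(K)}\|^2,\qquad\theta,\qquad \log\frac1\Delta-\sum_{k=1}^{2K}\frac{\tr P^k-1}{k}
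\]
tend to zero in probability, and $d\,\EE\|u^{(K)}-u^{(j)}\|^2=\frac12(\frac23)^j+o(1)$ for fixed $j$.
\end{proposition}

\begin{proof}
The last claim is immediate from Lemma~\ref{lem:walks}. Write $P^K=\mathbf 1u^{(K)}+E$, where $\mathbf 1$ is the column of ones. Since $u^{(K)}$ is the average row of $P^K$, the same lemma gives
\[
\EE\|E\|^2=\EE\|P^K\|^2-d\,\EE\|u^{(K)}\|^2\to0 .
\]
The matrices $P^K$ and $E$ induce the same map of $\RR^d/\RR\mathbf 1$. Schur's inequality therefore gives $\sum_\xi|\xi|^{2K}\le\|E\|^2$, with $\xi$ as in \eqref{eq:D}. If $\|E\|\le1/2$, then $1-|\xi|\ge1/(2K)$ for every $\xi$, and
\[
\sum_{k>2K}\frac{|\tr P^k-1|}{k}\le\sum_\xi\frac{|\xi|^{2K}}{2K(1-|\xi|)}\le\|E\|^2 .
\]
This proves the claim on $\Delta$, because $\log(1/\Delta)=\sum_{k\ge1}(\tr P^k-1)/k$.

Finally $u=uP^K=u^{(K)}+uE$, so $\|u-u^{(K)}\|\le2\|E\|\,\|u^{(K)}\|$. Since $d\,\|u^{(K)}\|^2$ has bounded mean, both $d\,\|u-u^{(K)}\|^2$ and $\theta\le\|u\|$ tend to zero in probability.
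\end{proof}

\subsection{The local law of the heights}
Normalize the heights by $h=2du$. The edges leaving a vertex $v$ then have lengths $p_vh_v$ and $(1-p_v)h_v$.

\begin{definition}\label{def:exp}
The \emph{exponential lengths} on $G_\kappa$ are constructed one ring at a time. Give the root a height with the Gamma law of parameter $2$. When a ring is attached at a vertex $v$ whose height is known, split $h_v$ uniformly between the two edges of the ring at $v$. Give all other edges of the ring independent exponential lengths of mean one. The height of each new vertex is the sum of the lengths of its two edges on this ring.
\end{definition}

\begin{proposition}\label{prop:local}
Suppose $\kappa_\mu\to\kappa$. The empirical distribution of the neighborhoods of fixed radius of the vertices of $G$, with their edge lengths, converges in probability to the law of the corresponding neighborhood in $G_\kappa$ with exponential lengths.
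\end{proposition}

\begin{proof}
Give the vertices of $G_\kappa$ independent uniform labels. On both graphs put
\[
h^{(j)}_v=2\sum_wP^j(w,v).
\]
This is a continuous function of a bounded labeled neighborhood of $v$, and on $G$ it equals $2du^{(j)}(v)$.

In $G_\kappa$ the vertices from which $v$ can be reached form a binary tree. So $h_v^{(j)}$ is a martingale in $j$, and $\EE\sum_wP^j(w,v)^2=(2/3)^j$. Replace the constant $2$ at each $w$ by an independent Gamma variable of parameter $2$. This changes $h_v^{(j)}$ by a variable with mean square $2(2/3)^j$. The result is again Gamma distributed with parameter $2$, because a uniform split of such a variable consists of two independent exponential variables. Hence $h^{(j)}_v$ converges to a limit $h_v$ with this Gamma law.

By the two-root convergence at the end of Section~\ref{sec:explore} and Chebyshev's inequality, the empirical distribution of labeled neighborhoods in $G$ converges in probability. By Proposition~\ref{prop:mix} we may let $j\to\infty$. It remains to identify the lengths $p_vh_v$ and $(1-p_v)h_v$ on $G_\kappa$. They have two properties.

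First, the lengths on any one ring are independent exponential variables. Indeed the vertices from which its edges start have disjoint trees of ancestors, and each of them splits its height uniformly.

Second, a vertex $v$ separates $G_\kappa$ into an incoming and an outgoing branch, and the lengths in the two branches are independent given $h_v$. Indeed those in the incoming branch depend only on the labels in that branch. Those in the outgoing branch depend only on $h_v$, on $p_v$, and on the labels in the outgoing branch.

Adding rings one at a time, these two properties give the rule of Definition~\ref{def:exp}.
\end{proof}

\begin{corollary}\label{cor:irred}
We have $|\cR(\mu)|/|\cS(\mu)|\to1$.
\end{corollary}

\begin{proof}
We may pass to a subsequence along which $\kappa_\mu$ converges. If $\pi$ preserves $\{1,\dots,j\}$ with $d/2\le j<d$, then no edge leaves $\{j+1,\dots,d\}$. So $P$ has a stationary vector vanishing on half of the vertices. By Propositions~\ref{prop:mix} and~\ref{prop:local}, this has probability $o(1)$.

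The case $j<d/2$ reduces to this one by conjugating $\pi$ with $i\mapsto d+1-i$. That operation replaces $\rho$ by the conjugate of $\rho^{-1}$ under $i\mapsto d-i$, so it preserves $\cS(\mu)$.
\end{proof}

\section{Contiguity}\label{sec:contig}

By a \emph{cycle} of $G$ we now mean a directed cycle which has no repeated vertex and avoids $m$ and $d$. We write $|\gamma|$ for its number of edges and $q(\gamma)$ for the product of its transition probabilities. Put
\[
Y_R=\prod_{k=1}^Re^{-1/k}\prod_{|\gamma|\le R}\frac1{1-q(\gamma)} .
\]

\begin{lemma}\label{lem:cycles}
For fixed $R$, the numbers of cycles of lengths $1,\dots,R$ and the variable $Y_R$ converge jointly in law to $C_1,\dots,C_R$ and $W_R$. Furthermore
\[
\EE\Big(\sum_{R<|\gamma|\le2K}q(\gamma)-\sum_{R<k\le2K}\frac1k\Big)^2=O\big((2/3)^R\big)+o(1).
\]
\end{lemma}

\begin{proof}
A cycle of length $k$ with a chosen first vertex is specified by $k$ distinct vertices and a word of length $k$ in the letters ``lower'' and ``upper''. Its presence prescribes $k$ values of $\sigma$. The two constant words are impossible, since $\sigma$ and $\sigma'$ are $n$-cycles.

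For any other word, all but a proportion $O(k^2/n)$ of the choices of vertices are far along $\rho$ from each other and from $0$ and $d$. For these choices the prescription is admissible. By Corollary~\ref{cor:query}, the expected number of cycles of length $k\le2K$ is $c_k(1+O(K^2/n))$. In the same way, the expected number of tuples of a bounded number of disjoint cycles is the corresponding product, with a relative error of the same order.

Next consider two different cycles of length at most $2K$ through a common vertex. Two walks which start at that vertex and trace them have at least two collisions. One is the return to the start. Another occurs because some vertex is entered from two different vertices. Hence the expected sum of $q(\gamma)q(\gamma')$ over all such pairs is $O(K^4/n)$. In particular, cycles of bounded length are pairwise disjoint with probability tending to one.

The first assertion follows by the method of factorial moments, since the labels are independent of $G$. For the second, given $G$, the weight of a cycle of length $k$ has mean $2^{-k}$ and second moment $3^{-k}$. The expression in parentheses therefore has mean
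\[
\sum_{R<k\le2K}\Big(c_k2^{-k}-\frac1k\Big)+o(1)=O(2^{-R})+o(1),
\]
and variance at most $\sum_{k>R}c_k3^{-k}+o(1)$.
\end{proof}

\begin{lemma}\label{lem:W}
The variables $W_R$ converge almost surely and in $L^1$ to a positive variable $W$, and $\EE W=1/2$.
\end{lemma}

\begin{proof}
If $q$ is a product of $k$ uniform variables, then $\EE q^j=(j+1)^{-k}$. So $\EE(1-q)^{-1}=\zeta(k)$ for $k\ge2$, and $\EE(q/(1-q))^2=O(3^{-k})$ for $k\ge3$.

The factors of \eqref{eq:W} are independent, and the first two are integrable. Since $\sum c_k3^{-k}<\infty$, the product of the remaining factors, divided by its mean, is a martingale bounded in $L^2$. Its limit is positive almost surely by the zero-one law. Finally, with $c_1=0$,
\begin{align*}
\lim_{R\to\infty}\log\EE W_R
&=\sum_{k\ge1}\Big(\frac{c_k}{2^k}-\frac1k\Big)+\sum_{j\ge3}\sum_{k\ge1}\frac{c_k}{j^k}\\
&=-2\log2+\sum_{j\ge3}\log\frac{(j-1)^2}{j(j-2)}=-\log2 .\qedhere
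\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contig}]
The trace of $P^k$ is a sum of nonnegative terms indexed by closed paths. Keep only the iterates of cycles of length at most $R$, and the longer cycles traversed once. This gives
\[
\sum_{k\le2K}\frac{\tr P^k}k\ge\sum_{|\gamma|\le R}\ \sum_{j\le2K/R}\frac{q(\gamma)^j}j+\sum_{R<|\gamma|\le2K}q(\gamma).
\]
For irreducible $\pi$ we have $D\ge1/\Delta$. So Proposition~\ref{prop:mix}, Corollary~\ref{cor:irred} and Lemma~\ref{lem:cycles} show the following. For each $\varepsilon>0$, if first $R$ and then $g$ are large enough,
\begin{equation}\label{eq:lower}
D\ge e^{-\varepsilon}Y_R\quad\text{with probability at least }1-\varepsilon .
\end{equation}

Given $\eta>0$, choose $A\ge1$ with $\EE\min(W,A)>\frac12-\eta$, and take $\varepsilon=\eta/A$. Put $Y=\min(Y_R,A)$. For large $R$ and $g$, Lemmas~\ref{lem:cycles} and~\ref{lem:W} give $\EE Y=\frac12+O(\eta)$. By \eqref{eq:lower}, $\EE(Y-D)_+=O(\eta)$. By \eqref{eq:mean}, $\EE D=\frac12+o(1)$. Therefore
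\begin{equation}\label{eq:L1}
\EE|D-Y|=\EE(D-Y)+2\,\EE(Y-D)_+=O(\eta).
\end{equation}

Thus $D$ is approximated in $L^1$ by bounded variables, whose limits in law approximate $W$. It follows that $D$ is uniformly integrable and converges in law to $W$. By Theorem~\ref{thm:formula} and Corollary~\ref{cor:irred}, $d\bP_\mu/d\bQ_\mu=(2+o(1))D$. Uniform integrability gives one direction of contiguity, and the positivity of $W$ gives the other.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iet}]
Take conditional expectations given $\pi$ in \eqref{eq:L1}. The normalized weight of $\pi$ then converges in law to
\[
2\,\EE(W\mid C_2,C_3,\dots)=2e^{-1}\prod_{k\ge2}e^{-1/k}\zeta(k)^{C_k}.
\]
By the computation in Lemma~\ref{lem:W}, this is the product in (1).

For (2), contiguity carries Propositions~\ref{prop:mix} and~\ref{prop:local} over to $\bP_\mu$. Since $\theta\to0$, condition \eqref{eq:domain} gives $|h|/T\to1$. So the heights have limiting density $he^{-h}$, whatever the limit points of $\kappa_\mu$ are. Lemma~\ref{lem:areas} gives the widths.
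\end{proof}

\section{The local limit}\label{sec:local}

Fix $t>0$. Let $\Sigma_t$ be the following random pointed surface with boundary. Take $G_\kappa$ with exponential lengths, and multiply all lengths and heights by $t$. To each vertex attach a rectangle of the given height, and glue vertical sides according to the edges. The areas are independent and exponential of mean one, except at the root, where the area has the Gamma law of parameter $2$. The base point is uniform in the root rectangle.

\begin{lemma}\label{lem:sweep}
For every $R$ and $\varepsilon>0$ there are $t$ and a coupling of $\Sigma_t$ with $\Pi_\kappa$ in which $\Sigma_t\subset\Pi_\kappa$ and the base points agree. With probability at least $1-\varepsilon$, the $R$-neighborhood of the base point is covered by finitely many rectangles of $\Sigma_t$ and stays away from their horizontal sides.
\end{lemma}

\begin{proof}
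On the vertical axis of each half-plane sheet, mark the initial segment of an independent exponential length of mean $t$. In the first sheet do this both upwards and downwards.

Move the marked segment of the first sheet to the right and to the left, in each case until it meets a singular point. The region swept out is the root rectangle. If its height is $h$, the two distances traveled are independent and exponential with rate $h$. So this rectangle and its base point have the required law.

Suppose that a moving segment of length $h$ stops at a singular point. This point is uniform on the segment, and its mark $k$ has law $\kappa$. It divides the segment into two vertical prongs. The other $2k-2$ prongs at this point are the marked segments of the new sheets, and their lengths are independent exponential variables. This is the rule of Definition~\ref{def:exp}, scaled by $t$.

Any two consecutive prongs form a vertical segment. Move each of these segments, other than the one which has just arrived, horizontally away from the singular point until it meets the next one. Every piece of a moving segment travels away from the axis of the sheet containing it, through territory that has not been explored. So it meets no slit before it meets a singular point, and the area it sweeps is an independent exponential variable of mean one. The rectangles obtained in this way form a copy of $\Sigma_t$.

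The $R$-neighborhood involves finitely many sheets. For large $t$, with probability at least $1-\varepsilon$, all their marked segments are longer than $R$. Consider the box in one of these sheets. The number of moving segments which cross it at a given abscissa is at most one more than the number of its singular points. At each stop such a segment grows by at most one new exponential length. After $j$ stops its length is almost surely $O(j)$, so the distances between consecutive stops have infinite sum. The box is therefore swept out after finitely many stops. The endpoints of the moving segments lie at the heights of the ends of marked segments, so they do not enter the box.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $R$ and $\varepsilon$, choose $t$ as in Lemma~\ref{lem:sweep}. Present $X$ by the datum satisfying \eqref{eq:domain} with $T=2dt$. The reflection which may be needed is harmless, since the law of $\Pi_\kappa$ is invariant under it.

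By Theorem~\ref{thm:contig}, the convergences in probability in Propositions~\ref{prop:mix} and~\ref{prop:local} hold under $\bP_\mu$. In particular $|h|/T\to1$. So the empirical distribution of neighborhoods in $G$, with their actual edge lengths, converges to that of $G_\kappa$ with exponential lengths multiplied by $t$. By Lemma~\ref{lem:areas} the areas are independent exponential variables. A uniform point $x\in X$ selects a rectangle with probability proportional to its area, and this changes the law of that area to the Gamma law of parameter $2$.

Hence the conditional law, given the datum, of the complex of rectangles within any fixed graph distance of $x$ converges in probability to the law of the corresponding part of $\Sigma_t$.

Choose the graph distance so large that, with probability at least $1-2\varepsilon$, this part of $\Sigma_t$ contains the $R$-neighborhood as in Lemma~\ref{lem:sweep}. On that event the $R$-neighborhood is an almost surely continuous function of the finitely many lengths involved. Its open slit boxes are disjoint in the complex, and they remain so in $X$, because distinct rectangles of $X$ have disjoint interiors. As $\varepsilon$ was arbitrary, both assertions follow.
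\end{proof}

\section{An example}\label{sec:example}

The proof of Theorem~\ref{thm:formula} also applies to tori with one marked point, and this gives a check on the normalizations. Here $d=2$, the permutation $\pi$ is the transposition, and $m=1$. From \eqref{eq:P},
\[
P=\begin{pmatrix}1-p&p\\1&0\end{pmatrix},\qquad \Delta=1+p,\qquad\theta=\frac p{1+p}.
\]
Thus $1/\Delta$ is the classical Gauss density of the continued fraction map, and $D=\log(1+p)/p$. The volume formula gives the known value
\[
\Vol\cH(0)=4\int_0^1\frac{\log(1+p)}{p}\,dp=\frac{\pi^2}3 .
\]

\end{document}
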